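\documentclass{article}
\usepackage[margin=1.25in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}[definition]{Remark}
\theoremstyle{plain}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{corollary}[definition]{Corollary}

\newcommand{\rr}{\mathbf{R}}
\newcommand{\cc}{\mathbf{C}}
\newcommand{\zz}{\mathbf{Z}}
\newcommand{\nn}{\mathbf{N}}
\newcommand{\e}{\mathrm{e}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\pp}{\mathbb{P}}
\newcommand{\ee}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
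\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\cube}{\mathsf{C}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Dom}{Dom}

\title{Tails of heat variation and maximal operator growth\\ in interacting quantum spin systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine, up to constants in the exponent, the tails of the two-time measurement distribution of heat for local perturbations of interacting quantum spin systems. The probability of a heat variation larger than $E$ is $\e^{-\Theta(E)}$ in dimension $d\geq2$ and $\e^{-\Theta(E\log E)}$ in non-integrable chains. This holds for generic interactions, for every non-trivial local perturbation, at every positive temperature and at almost every time. For $d\geq 2$, heat is therefore not conserved at the scale of large deviations, however weak the perturbation.

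The main step is a proof, at all positive temperatures, of the universal operator growth hypothesis in its formulation by moments and spectral tails. Our conditions on the interaction are explicit. Among spin-$\frac12$ models with a uniform symmetric nearest-neighbor coupling, they cover every non-commuting model in $d\geq2$ and every non-integrable chain.
\end{abstract}

\section{Introduction}

Suppose that a bounded perturbation $V$ is added to the Hamiltonian $H_0$ of a large system during a time $t$. Classically, the change $\Delta Q$ of $H_0$ is at most $2\sup|V|$. In quantum mechanics, $\Delta Q$ is defined as the difference between the outcomes of two measurements of $H_0$ \cite{Kur,Tas}, and its law $\pp_t$ need not have bounded support. The tails of $\pp_t$ measure how far the first law of thermodynamics can fail in a single experiment.

Benoist, Panati and Raqu\'epas \cite{BPR}, following \cite{BJPPP}, related these tails to the ultraviolet (UV) regularity of $V$. With $\delta=\ii[H_0,\,\cdot\,]$, they proved
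\begin{equation}\label{eq:BPR}
V\in\Dom\e^{\ii\gamma\delta/2}\cap\Dom\e^{-\ii\gamma\delta/2}\implies\sup_t\ee_t\big(\e^{\gamma|\Delta Q|}\big)<\infty ,
\end{equation}
and they showed that conditions of this type are necessary in three quasi-free models. In those models, slowly decaying tails are caused by a form factor, and a cutoff makes the left-hand side of \eqref{eq:BPR} true for all $\gamma$. In that case the probability of $|\Delta Q|>st$ decays faster than any exponential in $t$. This is heat conservation at the scale of large deviations. For several reservoirs it is expressed by the translation symmetry of the cumulant generating function, proposed in \cite{AGMT} and proved under UV conditions in \cite{BPP}.

A lattice spin system with a local $V$ has the strongest cutoff one can impose: finitely many states per site, and bounded interactions of finite range. Yet for $d\geq2$ the known estimates give the left-hand side of \eqref{eq:BPR} only for small $\gamma$. The question is whether this limitation is real, that is, whether interactions alone produce a UV obstruction to heat conservation.

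\medskip
We show that they do, and we find the order of the tails. Set
\begin{equation}\label{eq:scales}
\varphi(E)=\begin{cases}E&d\geq2,\\ E\log E&d=1,\end{cases}
\qquad
a_n=\begin{cases}n&d\geq2,\\ n/\log n&d=1.\end{cases}
\end{equation}
For the interactions of Section~\ref{sec:models}, every non-scalar local $V$ and every equilibrium state at positive temperature, we prove that for large $E$,
\begin{equation}\label{eq:main}
\e^{-C\varphi(E)}\leq\pp_t(|\Delta Q|>E)\leq\e^{-c\varphi(E)}.
\end{equation}
The upper bound holds for all $t$. The lower bound holds outside a set of times of measure at most $\e^{-E}$ in each unit interval. The constants $c$ and $C$ do not depend on $V$, so weak coupling does not help. The same bounds hold for two reservoirs at different temperatures. For $d\geq2$ it follows that the UV condition in \eqref{eq:BPR} fails for large $\gamma$, that a violation of heat conservation of order $t$ is only exponentially unlikely, and that the translation symmetry cannot hold for large translations.

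The interactions covered include an open dense set of full measure among the nearest-neighbor interactions, in every dimension and for every spin. For $d\geq2$ the same is true among the interactions of any range $r\geq2$. For spin $\frac12$ with a uniform symmetric nearest-neighbor coupling and $d\geq2$, we obtain a dichotomy: either $\Delta Q$ is bounded, as it is classically, or \eqref{eq:main} holds. For $d=1$ we obtain \eqref{eq:main} for all the non-integrable chains of this family.

\medskip
The lower bound rests on a statement of independent interest. The \emph{universal operator growth hypothesis} of Parker, Cao, Avdoshkin, Scaffidi and Altman \cite{PCASA} asserts that, in generic systems, local observables grow as fast as locality allows. In terms of the spectral measure $\nu$ of the autocorrelation function of $V$, we prove
\begin{equation}\label{eq:UOGH}
\Big(\int x^{2n}\dd\nu(x)\Big)^{1/2n}\asymp a_n,\qquad -\log\nu(|x|>E)\asymp\varphi(E).
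\end{equation}
This is the form of the hypothesis studied in \cite{Cao}. The upper bounds on the moments and tails are known \cite{Ara,ADH,PCASA}. The difficulty with lower bounds is that the terms of a long iterated commutator may cancel. Bouch \cite{Bou} excluded this for one specially designed model on $\zz^2$. Cao \cite{Cao} treated quantum Ising models, in which all terms can be given the same sign; see also \cite{Sir}. Shiraishi and Tasaki \cite{ST} obtained lower bounds on Lanczos coefficients, and studied complex-time singularities, for spin-$\frac12$ models in $d\geq2$. These works concern particular models. To our knowledge, \eqref{eq:UOGH} was not known for generic interactions, nor at arbitrary temperature for any of the models considered here.

For $d\geq 2$ we also prove that the Lanczos coefficients of $\nu$ satisfy $b_n\leq Cn$ and $(b_1\cdots b_n)^{1/n}\geq cn$. We do not prove the convergence of $b_n/n$, which is the strongest form of the hypothesis in \cite{PCASA}. Nor do we prove that a large deviation principle exists; our bounds do not need one.

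\medskip
The proof has four parts. For $d\geq2$ we use lattice trees with many growth orders, an idea due to Bouch \cite{Bou} and also used in \cite{Cao}. We observe that the sum over all growth orders factorizes into injective local maps, so that no sign condition is needed. For $d=1$ we show that the failure of the integrability test of \cite{GM,Hok} allows defects to be inserted in the longest commutator string. A Phragm\'en--Lindel\"of argument turns this into the full growth rate. The study of longest strings goes back to Shiraishi's work on conservation laws \cite{Shi}. Next, we compare the norms defined by all thermal states on the operators produced by $n$ commutators. This combines averaging over local unitaries, as in \cite{AAKS,BLMT}, with an inclusion--exclusion formula of the kind used in \cite{LZ}. Finally, a test operator in the commutant of the observables transfers the spectral tails to $\pp_t$, uniformly in time.

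\paragraph{Structure.}
Section~\ref{sec:general} derives \eqref{eq:main} and \eqref{eq:UOGH} from a growth property that involves no state. Section~\ref{sec:models} states that the models have this property, and Section~\ref{sec:proofs} proves it. Appendix~\ref{app:test} contains the algebraic lemma about the integrability test. In Appendix~\ref{app:check} we verify our hypotheses for generic interactions and for spin $\frac12$.

\section{From operator growth to the tails of heat}\label{sec:general}

\subsection{Setup}

We refer to \cite{BR} for quantum spin systems and modular theory. Fix $q\geq2$. Let $\fm$ be the algebra of complex $q\times q$ matrices and $\fg$ the subspace of traceless ones. Let $\cO$ be the quasi-local algebra over $\zz^d$ with one copy of $\fm$ per site. Its tracial state is $\tr$, and $\|A\|_2=\tr(A^*A)^{1/2}$.

An \emph{interaction} is a uniformly bounded family of self-adjoint operators $\Phi(X)\in\fg^{\otimes X}$ that vanish when the $\ell^\infty$-diameter of $X$ exceeds some range $r$. The non-zero $\Phi(X)$ are its \emph{terms}. We fix $\Phi$ and write $H_0=\sum_X\Phi(X)$, $L=[H_0,\,\cdot\,]$ and $\tau^t=\e^{\ii tL}$. For $d=1$ we assume that $\Phi$ has range one, which can be arranged by grouping sites.

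We call a state $\omega$ \emph{thermal} if it is $\tau$-invariant and is a $(\varsigma,1)$-KMS state for the dynamics $\varsigma$ of some interaction $\Psi$. Every $(\tau,\beta)$-KMS state with $0\leq\beta<\infty$ is thermal. So is a product of KMS states of decoupled reservoirs at different temperatures.

We work in the GNS representation of a thermal state, with cyclic vector $\Omega$. The Liouvillean $\cL$ is defined by $\e^{\ii t\cL}A\Omega=\tau^t(A)\Omega$. The modular operator $\Delta_\omega$ and the modular conjugation $\cJ$ commute with $\e^{\ii t\cL}$. Let $V$ be a self-adjoint local observable, and let $\Lambda$ be the set of sites on which it acts non-trivially.

\begin{definition}
The law $\pp_t$ of the \emph{heat variation} $\Delta Q$ is the spectral measure of $\cL$ for the vector $\e^{-\ii t(\cL+V)}\Omega$. For $u\in[0,\frac12]$, $\nu_u$ is the spectral measure of $\cL$ for the vector $\Delta_\omega^uV\Omega$.
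\end{definition}

This $\pp_t$ is the measure of \cite[Definition 3.1]{BPR}. The measure $\nu_0$ is the usual spectral function of $V$, and $\nu_{1/4}$ is its symmetrized (Wightman) version. Since $\|\Delta_\omega^uA\Omega\|\leq\|A\|$, we have for every polynomial $p$
\begin{equation}\label{eq:poly}
\int|p|^2\dd\nu_u=\|\Delta_\omega^u\,(p(L)V)\,\Omega\|^2 .
\end{equation}

\begin{definition}
The observable $V$ has \emph{maximal growth} with constant $\kappa>0$ if $\|L^nV\|_2\geq(\kappa a_n)^n$ for all large $n$.
\end{definition}

Throughout, $c$ and $C$ are positive constants that may change from line to line. They may depend on $\Phi$, $\Psi$ and $\kappa$, but not otherwise on $V$. Constants $C_V$, and the meaning of ``large'', may depend on $V$.

\subsection{Results}

The upper bounds need no hypothesis. They are essentially contained in \cite{Ara,ADH,BPR}, and we include a short proof.

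\begin{proposition}\label{prop:upper}
For large $n$ and $E$,
\[
\|L^nV\|\leq(Ca_n)^n,\qquad \nu_u(|x|>E)\leq\e^{-c\varphi(E)},\qquad\sup_{t\in\rr}\pp_t(|\Delta Q|>E)\leq\e^{-c\varphi(E)} .
\]
\end{proposition}

\begin{theorem}\label{thm:spectral}
Let $\omega$ be thermal and let $V$ have maximal growth. For $u\in[0,\frac12]$ and large $n$ and $E$,
\[
(ca_n)^{2n}\leq\int x^{2n}\dd\nu_u(x)\leq(Ca_n)^{2n},\qquad\nu_u(|x|>E)\geq\e^{-C\varphi(E)} .
\]
\end{theorem}

\begin{theorem}\label{thm:heat}
Let $\omega$ be thermal and let $V$ have maximal growth. There is $E_0$ such that, for all $E\geq E_0$, the set
\[
\big\{t\in\rr:\pp_t(|\Delta Q|>E)<\e^{-C\varphi(E)}\big\}
\]
has Lebesgue measure at most $\e^{-E}$ in every interval of length one. In particular, for almost every $t$, \eqref{eq:main} holds for all large $E$.
\end{theorem}

\begin{corollary}\label{cor:LD}
Assume in addition that $d\geq2$.
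\begin{enumerate}[label=(\roman*)]
\item For $\gamma>C$, $\ee_t(\e^{\gamma|\Delta Q|})=\infty$ for almost every $t$, and the left-hand side of \eqref{eq:BPR} is false.
\item For every $s>0$ and all $t>0$ outside a set of finite measure,
\[
\e^{-Cst}\leq\pp_t(|\Delta Q|>st)\leq\e^{-cst}.
\]
\end{enumerate}
\end{corollary}

\begin{remark}
For several reservoirs, $\Delta Q$ is the sum of their heat variations. The translation symmetry of \cite{AGMT,BPP}, applied at the origin with translations $\pm\theta$, says that $t^{-1}\log\ee_t(\e^{\mp\theta\Delta Q})\to0$. By (i), it is false for large $\theta$. The restriction to bounded translations in \cite{BPP} thus cannot be removed for the models of Section~\ref{sec:high}.
\end{remark}

\subsection{Proofs}

A \emph{word} is a sequence of terms $\Phi(X_1),\dots,\Phi(X_n)$, called its letters. Its \emph{value} is $\ad\Phi(X_n)\cdots\ad\Phi(X_1)V$, and $L^nV$ is the sum of the values of the words of length $n$. The value vanishes unless each $X_i$ meets the set $\Lambda\cup X_1\cup\dots\cup X_{i-1}$ of sites \emph{covered} before it.

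Let $\cF_n$ be the family of all subsets of the sets $\Lambda\cup X_1\cup\dots\cup X_n$ with this property. For large $n$, each such set has at most $Cn$ sites. It can be explored from $\Lambda$ with at most $Cn$ yes-or-no questions, so $|\cF_n|\leq C^n$.

The clock-and-shift matrices form an orthonormal basis of $\fm$ made of unitaries and containing $\one$. We call their finite tensor products \emph{strings}. Let $\|A\|_1$ be the sum of the moduli of the coefficients of $A$ in the basis of strings, and let $\cO_n$ be the span of the strings with support in $\cF_n$. Then $p(L)V\in\cO_n$ when $\deg p\leq n$. For large $n$ and $A\in\cO_n$,
\begin{equation}\label{eq:norms}
\|A\|_2\leq\|A\|\leq\|A\|_1\leq C^n\|A\|_2,\qquad\|L^kA\|_1\leq(C(n+k))^k\|A\|_1 .
\end{equation}
Indeed, $\dim\cO_n\leq C^n$, $L\cO_n\subset\cO_{n+1}$, and at most $Cn$ terms meet a given set of $\cF_n$.

We also use the unitaries $\Gamma_t=\e^{-\ii t(\cL+V)}\e^{\ii t\cL}\in\cO$. They are smooth in $t$ and satisfy
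\begin{equation}\label{eq:cocycle}
\Gamma_{t+s}=\Gamma_t\,\tau^{-t}(\Gamma_s).
\end{equation}
The measure $\pp_t$ is the spectral measure of $\cL$ for $\Gamma_t\Omega$.

\begin{proof}[Proof of Proposition~\ref{prop:upper}]
Put $L_VA=LA+VA$. We first show that $\|L^nV\|$ and $\|L_V^n\one\|$ are at most $(Ca_n)^n$ for large $n$. For $d\geq2$ this follows by counting words.

For $d=1$, keep track of an interval that contains $\Lambda$ and the covered sites. At each step, either one of two bonds extends the interval, or an operator of norm at most $C\times(\text{length})+\|V\|$ acts inside it. With $s$ the number of extensions, we get the bound $C^n\max_{s\leq n}(s+C_V)^{n-s}$. Write $s+C_V=xa_n$. If $x\leq1$, then $(s+C_V)^{n-s}\leq a_n^n$. If $x\geq1$ and $n$ is large, then $s\log(s+C_V)\geq xn/4$, so $(s+C_V)^{n-s}\leq(a_nx\e^{-x/4})^n\leq(2a_n)^n$.

By \eqref{eq:cocycle}, $\tau^{-s}(\Gamma_t)=\Gamma_s^*\,\Gamma_t\,\tau^{-t}(\Gamma_s)$. We differentiate $n$ times at $s=0$, where the $k$-th derivative of $\Gamma_s$ is $(-\ii L_V)^k\one$. This gives $\|\cL^n\Gamma_t\Omega\|\leq(Ca_n)^n$ for large $n$, uniformly in $t$. Both tail bounds follow from Markov's inequality with $n=\lfloor c\varphi(E)\rfloor$.
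\end{proof}

We now compare the thermal norms with $\|\cdot\|_1$. For a string $U$ with $p$ sites, the $k$-th derivative of $\varsigma^t(U)$ has norm at most $C^k(p+Ck)^k\leq C^kk!\,\e^{p+Ck}$. Hence there is $a>0$, depending only on $\Psi$, such that
\[
N(X):=\sup_{|\operatorname{Im}z|\leq a}\|\varsigma^z(X)\|
\]
is well defined for local $X$ and satisfies $N(U)\leq2\e^p$. Set $\theta=a/(\frac12+a)$.

\begin{lemma}\label{lem:interp}
For local $X$ and $u,u'\in[0,\frac12]$, we have $\|\Delta_\omega^uX\Omega\|\leq\|\Delta_\omega^{u'}X\Omega\|^\theta N(X)^{1-\theta}$.
\end{lemma}

\begin{proof}
Each of the vectors $\Delta_\omega^{\pm a}X\Omega$ has the form $Y\Omega$ with $Y\in\cO$ and $\|Y\|\leq N(X)$. Also $\|\Delta_\omega^{1/2}Y\Omega\|=\|Y^*\Omega\|$. So the log-convex function $u\mapsto\|\Delta_\omega^uX\Omega\|$ is at most $N(X)$ on $[-a,\frac12+a]$. Now $u$ is a convex combination of $u'$ and an endpoint of this interval, in which $u'$ has weight at least $\theta$.
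\end{proof}

\begin{proposition}\label{prop:compare}
For large $n$, all $A\in\cO_n$ and all $u\in[0,\frac12]$,
\[
\|\Delta_\omega^uA\Omega\|\geq c^n\|A\|_1 .
\]
\end{proposition}

The support of $A$ can have of the order of $n^d$ sites. The point of the proposition is that the loss is exponential in $n$ only.

\begin{proof}
Let $\|A\|_1=1$. Let $\mathsf E_x$ be the normalized partial trace at $x$, that is, the average of $B\mapsto U^*BU$ over the strings supported in $\{x\}$. For $B\in\cO_{2n}$,
\begin{equation}\label{eq:incl}
\tr(B)\one=\sum_{S\in\cF_{2n}}(-1)^{|S|}\prod_{x\in S}(1-\mathsf E_x)B .
\end{equation}
To see this, let $B$ be a string with support $X\in\cF_{2n}$. The product leaves $B$ unchanged if $S\subset X$ and annihilates it otherwise. All subsets of $X$ belong to $\cF_{2n}$, and $\sum_{S\subset X}(-1)^{|S|}$ vanishes unless $X$ is empty.

Apply $\omega$ to \eqref{eq:incl} with $B=A^*A\in\cO_{2n}$ and expand the products. We obtain $\|A\|_2^2\leq C^n\max_U\|AU\Omega\|^2$, where $U$ runs over the strings in $\cO_{2n}$. By \eqref{eq:norms}, one of them satisfies $\|AU\Omega\|\geq c^n$. Both $N(A)$ and $N(AU)$ are at most $C^n$. Lemma~\ref{lem:interp} for $X=AU$ gives
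\[
c^n\leq\|\Delta_\omega^{1/2}AU\Omega\|=\|U^*A^*\Omega\|=\|A^*\Omega\|=\|\Delta_\omega^{1/2}A\Omega\| .
\]
The same lemma for $X=A$ ends the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:spectral}]
The moment bounds follow from \eqref{eq:poly} and Propositions~\ref{prop:upper} and~\ref{prop:compare}. For large $n$, the set $\{|x|\leq ca_n/2\}$ carries at most half of the moment of order $2n$. By the Cauchy--Schwarz inequality,
\[
\nu_u(|x|>ca_n/2)\geq\frac{(ca_n)^{4n}}{4(Ca_{2n})^{4n}}\geq\e^{-Cn}.
\]
The least $n$ with $ca_n/2\geq E$ is at most $C\varphi(E)$.
\end{proof}

\begin{lemma}\label{lem:commutant}
For all $t,s\in\rr$ and $E>0$,
\[
|s|\,\nu_{1/4}(|x|>4E)\leq C_V\Big(s^2+\pp_t(|\Delta Q|>E)^{1/2}+\pp_{t+s}(|\Delta Q|>E)^{1/2}\Big).
\]
\end{lemma}

\begin{proof}
Fix a smooth even function $\chi(x)=\int k(y)\e^{\ii xy}\dd y$ with values in $[0,1]$, equal to $1$ on $[-3,3]$ and supported in $[-4,4]$. Put
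\[
W=V-\int k(y)\,\tau^{y/E}(V)\dd y,\qquad W'=\cJ\tau^{-t}(W)\cJ .
\]
The operator $W$ is self-adjoint, $\|W\|\leq C\|V\|$ and $W\Omega=(1-\chi(\cL/E))V\Omega$.

Let $\xi$ and $\xi'$ have spectral support in $[-E,E]$ for $\cL$. For any bounded $Y$, the Fourier transform of $y\mapsto\langle\xi,\e^{\ii y\cL}Y\e^{-\ii y\cL}\xi'\rangle$ is supported in $[-2E,2E]$. Taking $Y=\cJ\tau^{-t}(V)\cJ$, we find $\langle\xi,W'\xi'\rangle=0$. Therefore
\[
|\langle W'\Gamma_t\Omega,\Gamma_{t+s}\Omega\rangle|\leq\|W\|\Big(\pp_t(|\Delta Q|>E)^{1/2}+\pp_{t+s}(|\Delta Q|>E)^{1/2}\Big).
\]
On the other hand, $W'$ commutes with $\Gamma_t$. By \eqref{eq:cocycle},
\[
\langle W'\Gamma_t\Omega,\Gamma_{t+s}\Omega\rangle=\langle W'\Omega,\tau^{-t}(\Gamma_s)\Omega\rangle=\langle\cJ W\Omega,\Gamma_s\Omega\rangle ,
\]
which does not depend on $t$. The vector $\cJ W\Omega=\Delta_\omega^{1/2}W\Omega$ is orthogonal to $\Omega$, and $\|\Gamma_s\Omega-\Omega+\ii sV\Omega\|\leq C_Vs^2$. Finally,
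\[
\langle\Delta_\omega^{1/2}W\Omega,V\Omega\rangle=\int(1-\chi(x/E))\dd\nu_{1/4}(x)\geq\nu_{1/4}(|x|>4E).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:heat} and Corollary~\ref{cor:LD}]
By Theorem~\ref{thm:spectral}, for large $E$ we have $\nu_{1/4}(|x|>4E)\geq\eta:=\e^{-C\varphi(E)}$, where we may take $C\geq2$. Call $t$ bad if $\pp_t(|\Delta Q|>E)<\eta^6$. If $t$ and $t+s$ are bad and $|s|\leq\eta/(2C_V)$, Lemma~\ref{lem:commutant} gives $|s|\leq4C_V\eta^2$. A unit interval is covered by at most $1+2C_V/\eta$ intervals of length $\eta/(2C_V)$. Its bad times thus have measure at most $(1+2C_V/\eta)4C_V\eta^2\leq\e^{-E}$.

The statement for almost every $t$ follows from the Borel--Cantelli lemma along integer values of $E$. Together with \eqref{eq:BPR}, it gives (i). For (ii), use $E=s(j+1)$ on the interval $[j,j+1]$, and Proposition~\ref{prop:upper}.
\end{proof}

\section{Maximal growth in interacting lattice models}\label{sec:models}

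We consider two geometries. In the first, $\Phi$ is translation invariant, and we call $V$ \emph{non-trivial} if it is not a multiple of $\one$. In the second, we remove from a translation-invariant interaction the terms that meet both $\{x_1<0\}$ and $\{x_1\geq0\}$. This leaves two reservoirs, which may have different temperatures. We then call $V$ non-trivial if $\Lambda$ meets $\{x_1\geq0\}$, as it does whenever $V$ couples the reservoirs. The hypotheses below refer to the translation-invariant interaction.

A nearest-neighbor model has the form
\[
H_0=\sum_x\sum_{i=1}^dh^i_{x,x+e_i}+\sum_xf_x,\qquad h^i\in\fg\otimes\fg,\quad f\in\fg .
\]
We write $h\in\fg\otimes\fg$ as $h=\sum_{a=1}^DS_a\otimes T_a$ with both families linearly independent, and we denote by $\cS(h)$ the span of the $S_a$. A set of matrices is \emph{irreducible} if only the scalars commute with it. The Pauli matrices are $\sigma^1,\sigma^2,\sigma^3$.

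\subsection{Dimension two and higher}\label{sec:high}

\begin{theorem}\label{thm:high}
Let $d\geq2$ and assume one of the following.
\begin{enumerate}[label=(A\arabic*)]
\item The model is nearest-neighbor and $\cS(h^1)\cap\cS(h^2)$ is irreducible.
\item The model is nearest-neighbor, $q=2$, $h^i=J_i\,\sigma^3\otimes\sigma^3$, $J_1J_2\neq0$ and $[f,\sigma^3]\neq0$.
\item The range is $r\geq2$. With $\cube=\{0,\dots,r\}^d$, the term $\Phi(\cube)$ commutes with no non-scalar matrix at the site $0$, and with none at the site $re_2$.
\end{enumerate}
Then there is $\kappa>0$ such that, for every non-trivial local $V$, all large $n$ and every monic polynomial $p$ of degree $n$,
\[
\|p(L)V\|_2\geq(\kappa n)^n .
\]
In particular, $V$ has maximal growth with constant $\kappa$.
\end{theorem}

The Lanczos coefficients $b_n$ of $\nu_u$ are the off-diagonal entries of its Jacobi matrix.

\begin{corollary}\label{cor:lanczos}
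In the setting of Theorem~\ref{thm:high}, for every thermal state, every $u\in[0,\frac12]$ and large $n$, we have $b_n\leq Cn$ and $(b_1\cdots b_n)^{1/n}\geq cn$.
\end{corollary}

\subsection{Non-integrable chains}

For $d=1$ write $h=h^1$. Let $M$ be the $D\times D$ matrix with entries $M_{ab}=[T_a,S_b]\in\fg$. In products of such matrices we multiply entries by the tensor product, so that $M^m$ has entries in $\fg^{\otimes m}$.

\begin{definition}\label{def:test}
The bond $h$ is \emph{injective} if $\{S_a\}$ and $\{T_a\}$ are irreducible and the $D^2$ entries of $M^{m_0}$ are linearly independent for some $m_0$. The chain \emph{passes the three-site test} if there is $Y\in\fg\otimes\fg$ such that the formal commutator of $H_0$ with
\[
\sum_x\big([h_{x-1,x},h_{x,x+1}]+Y_{x,x+1}\big)
\]
is a sum of operators acting on at most two adjacent sites.
\end{definition}

The condition on $M$ is the usual injectivity condition for matrix product states \cite{FNW}; it passes from $m_0$ to all $m\geq m_0$. The test is Hokkyo's version \cite{Hok} of the integrability test of Grabowski and Mathieu \cite{GM}. It is a finite linear system.

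\begin{theorem}\label{thm:chain}
Let $d=1$ and assume one of the following.
\begin{enumerate}[label=(B\arabic*)]
\item The bond $h$ is injective and the chain fails the three-site test.
\item $h=J_1\,\sigma^1\otimes\sigma^1+J_2\,\sigma^2\otimes\sigma^2$ with $J_1J_2\neq0$, and $[f,\sigma^3]\neq0$.
\item $h=J\,\sigma^3\otimes\sigma^3$ and $f=\mu\sigma^1+\mu'\sigma^3$ with $J\mu\mu'\neq0$.
\end{enumerate}
Then there is $\kappa>0$ such that every non-trivial local $V$ has maximal growth with constant $\kappa$.
\end{theorem}

\begin{remark}
Some non-integrability is needed. If $f$ is a multiple of $\sigma^3$ in (B2), then $H_0$ and $V=\sigma^3_0$ are quadratic in Jordan--Wigner fermions, and $\|L^nV\|\leq C^n$.
\end{remark}

\subsection{Generic interactions and spin one-half}

\begin{proposition}\label{prop:generic}
For every $q\geq2$, each of the conditions (A1), (A3) and (B1) holds outside a proper algebraic subset of the corresponding real vector space of translation-invariant interactions.
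\end{proposition}

Any symmetric coupling of two spins $\frac12$ can be diagonalized by a rotation. Consider therefore
\begin{equation}\label{eq:half}
H_0=\sum_{\langle x,y\rangle}\sum_{a=1}^3J_a\,\sigma^a_x\sigma^a_y+\sum_xf_x .
\end{equation}

\begin{corollary}\label{cor:half}
Let $H_0$ be given by \eqref{eq:half}, let $\omega$ be thermal and let $V$ be non-trivial.
\begin{enumerate}[label=(\roman*)]
\item Let $d\geq2$. If all terms of $H_0$ commute, then $|\Delta Q|$ is almost surely bounded, uniformly in $t$. Otherwise Theorems~\ref{thm:spectral} and~\ref{thm:heat} and Corollary~\ref{cor:LD} apply.
\item Let $d=1$. Theorems~\ref{thm:spectral} and~\ref{thm:heat} apply, except possibly in the following cases:
\begin{itemize}
\item all $J_a$ vanish;
\item exactly one $J_a$ is non-zero, and the field is parallel or orthogonal to its axis;
\item exactly two $J_a$ are non-zero, and the field is parallel to the third axis;
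\item all $J_a$ are non-zero, and $[f\otimes\one+\one\otimes f,h]=0$.
\end{itemize}
\end{enumerate}
\end{corollary}

The exceptions in (ii) are the commuting, free-fermion and Bethe-solvable chains. All the other chains are non-integrable, in the sense that they have no non-trivial local conserved quantity \cite{SCS}.

\section{Proofs for the lattice models}\label{sec:proofs}

\subsection{Preliminaries}\label{sec:prelim}

In this section, orthogonality and projections refer to $\|\cdot\|_2$. We use repeatedly that a lower bound $\|BA\|_2\geq c\|A\|_2$ on a subspace persists when $B$ is tensored with an identity map.

For the nearest-neighbor models we define an integer $\iota$, a subspace $\fa\subset\fg$ and, for $y=x+e_1$ or $y=x+e_2$, a map $B_{xy}$, as follows:
\[
\begin{array}{llll}
\iota=1,&\fa=\fg,&B_{xy}=\ad h_{xy}&\text{in cases (A1), (B1), (B2);}\\[2pt]
\iota=2,&\fa=\operatorname{span}(\sigma^1,\sigma^2),&B_{xy}=\ad f_y\,\ad h_{xy}&\text{in the Ising cases (A2), (B3).}
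\end{array}
\]
On operators that are trivial at $y$, $B_{xy}$ acts as a map $\fm\to\fm\otimes\fm$. By hypothesis, this map vanishes on $\fa^\perp$ and sends $\fa$ injectively into $\fa\otimes\fa$.

After a translation we may assume that
\begin{equation}\label{eq:seed}
\Lambda\subset\{x_1\leq0\}\quad\text{and $V$ has a non-zero component in $\fa$ at the site $0$.}
\end{equation}
In both geometries, all terms supported in $\{x_1\geq0\}$ are then present. For $\iota=1$ it suffices to move the lexicographic maximum of $\Lambda$ to $0$, and we do the same in case (A3). For $\iota=2$, it may happen that $V$ commutes with $\sigma^3_x$ at all sites $x\in\Lambda$ of maximal first coordinate. Then $LV$ extends no further to the right than $V$, and at such a site $[\sigma^3_x,LV]=[[\sigma^3_x,f_x],V]\neq0$, because $\sigma^3$ and $[\sigma^3,f]$ generate $\fm$. In that case we replace $V$ by $\ii LV$, which only shifts the powers of $L$ by one. We normalize $\|V\|_2=1$.

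\subsection{Proofs for dimension two and higher}

For an edge $b$ of a rooted tree, let $w(b)$ be the number of edges in the branch that starts with $b$. The following is a self-similar variant of the construction in \cite{Bou}.

\begin{lemma}\label{lem:tree}
There are trees $\cT_j\subset\nn^2$, rooted at $0$ and with $n_j$ edges, such that:
\begin{enumerate}[label=(\roman*)]
\item each child is obtained from its parent by adding $e_1$ or $e_2$, and vertices that are neighbors in $\zz^2$ are joined by an edge;
\item the only vertices with $x_1\leq1$ are $0$ and $e_1$;
\item $4^j\leq n_j\leq C4^j$ and $\prod_bw(b)\leq C^{n_j}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\ell_j=2\cdot3^j$, and let $\cT_1$ be the segment from $0$ to $\ell_1e_1$. For $j\geq2$, let $\cT_j$ consist of the segment from $0$ to $\ell_je_1$ and four copies of $\cT_{j-1}$, reflected in the diagonal and rooted at $2i\ell_{j-2}e_1$, $i=1,\dots,4$. By induction $\cT_j\subset[0,\ell_j]\times[0,\ell_{j-1}]$, since $9\ell_{j-2}=\ell_j$. The copies are at distance at least $\ell_{j-2}\geq2$ from one another. Each has a single vertex at height $1$, directly above its root. This gives (i) and (ii).

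We have $n_j=4n_{j-1}+\ell_j$. The sums $W_j=\sum_b\log w(b)$ satisfy $W_j\leq4W_{j-1}+\ell_j\log n_j$. As $\sum_jj(3/4)^j<\infty$, (iii) follows.
\end{proof}

We shall use two elementary facts about the orderings of the nodes of a rooted tree in which each node comes after its parent. First, if there are $n$ nodes, the number of orderings is $n!$ divided by the product of the sizes of the subtrees rooted at the nodes. Second, choosing an ordering is the same as choosing, independently at each branching, a shuffle of the branches. So in a uniformly random ordering, the relative orders of siblings at different branchings are independent.

\begin{lemma}\label{lem:top}
Under the hypotheses of Theorem~\ref{thm:high}, for large $j$ there are an integer $n'\in[n_j,3n_j]$ and an orthogonal projection $\Pi$ such that
\[
\Pi L^kV=0\quad(k<n'),\qquad\|\Pi L^{n'}V\|_2\geq(cn')^{n'} .
\]
\end{lemma}

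\begin{proof}
Write $\cT=\cT_j$ and $n=n_j$.

\emph{Cases (A1) and (A2).} Place $\cT$ in the plane spanned by $e_1$ and $e_2$. Let $\Pi$ project onto $\fa$ at every site of $\cT\setminus\{0\}$, and let $n'=\iota n$.

Consider a word whose value is not annihilated by $\Pi$. For each $y\in\cT\setminus\{0\}$, the first letter that contains $y$ is a bond joining $y$ to a site covered earlier. These $n$ letters are distinct. In case (A2) the letter $f_y$ must occur too, since otherwise the value commutes with $\sigma^3_y$. So the word has length at least $n'$.

Suppose that the length is $n'$. Then there are no other letters, and only sites of $\Lambda\cup\cT$ are covered. By \eqref{eq:seed} and Lemma~\ref{lem:tree}(i)--(ii), each $y$ is reached through the bond from its parent. In case (A2), $f_y$ comes after this bond and before the bonds to the children of $y$, or else the value vanishes. The contributing words are therefore the orderings of the edges of $\cT$, each edge being split in two in case (A2). Their number is
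\[
\mathcal N\geq\frac{n'!}{\prod_b(\iota w(b))^\iota}\geq c^n\,n'! .
\]

Letters with disjoint supports commute, so the value of such a word depends only on the order of the two sibling bonds at each branching. By independence, $\mathcal N^{-1}\Pi L^{n'}V$ is obtained from $V$ by applying one map for each vertex $x$ that has children, starting from the root. If $x$ has one child $y$, this map is $B_{xy}$. If it has two children $y$ and $y'$, the map is
\begin{equation}\label{eq:vertex}
p\,B_{xy'}B_{xy}+(1-p)\,B_{xy}B_{xy'}:\ \fa\to\fa\otimes\fa\otimes\fa
\end{equation}
for some $p\in[0,1]$.

The map \eqref{eq:vertex} is injective. Indeed, let $S$ be a self-adjoint element of $\cS(h^1)\cap\cS(h^2)$. Suitable linear functionals at $y$ and $y'$ turn both $B_{xy}$ and $B_{xy'}$ into $\ad S$. An element $A$ of the kernel thus satisfies $(\ad S)^2A=0$, hence $[S,A]=0$. These $S$ span $\cS(h^1)\cap\cS(h^2)$, so $A=0$. By compactness, \eqref{eq:vertex} is bounded below uniformly in $p$. Hence $\|\Pi L^{n'}V\|_2\geq\mathcal Nc^n\|B_{0,e_1}V\|_2$, and the last factor is non-zero by \eqref{eq:seed}.

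\emph{Case (A3).} To a vertex $v=(v_1,v_2)$ of $\cT$ associate the cube
\[
\cube_v=\cube+rv_1(1,1,1,\dots,1)+rv_2(1,-1,1,\dots,1).
\]
Two of these cubes are disjoint unless they belong to a parent and its child. In that case they share one site, which is the corner $0$ or $re_2$ of the child's cube. Their union $U$ satisfies $|U\setminus\{0\}|=n'(|\cube|-1)$ with $n'=n+1$. All sites of $U\setminus\{0\}$ are lexicographically positive, hence outside $\Lambda$. Let $\Pi$ project onto $\fg$ at each of them.

A letter covers at most $|\cube|-1$ new sites, so a contributing word has length at least $n'$. If the length is $n'$, each letter is supported on a full cube, with one old site and all other sites in $U\setminus\{0\}$. We claim by induction that these cubes are among the $\cube_v$. If the old site $y$ lies in $\Lambda$, it is the lexicographic minimum of the cube and $y\leq0<y+e_d$; thus $y=0$ and the cube is $\cube$. Otherwise the cube lies in $U$ and meets an earlier $\cube_v$ in exactly one site, so it is a cell of the grid $r\zz^d$. As $r\geq2$, it has an interior site, which belongs to no other cell. This proves the claim.

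The contributing words are thus the orderings of the vertices of $\cT$. There are at least $c^nn!$ of them, and they have the same value because sibling cubes are disjoint. Each letter acts by a map $\fg\to\fg^{\otimes\cube}$ that is injective by (A3). The bound follows as before.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:high}]
Given a large $n$, choose $j$ so that $n\leq n'\leq Cn$ in Lemma~\ref{lem:top}. If $V$ was replaced by $\ii LV$, return to the original $V$ by adding one to $n'$. For $p$ monic of degree $n$, $\Pi L^{n'-n}p(L)V=\Pi L^{n'}V$. By \eqref{eq:norms},
\[
(cn')^{n'}\leq\|L^{n'-n}p(L)V\|_1\leq(Cn')^{n'-n}\,C^n\,\|p(L)V\|_2 .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:lanczos}]
Scale $V$ so that $\nu_u$ is a probability measure. The product $b_1\cdots b_n$ is the least $L^2(\nu_u)$-norm of a monic polynomial of degree $n$. It is at least $(cn)^n$ by \eqref{eq:poly}, Proposition~\ref{prop:compare} and Theorem~\ref{thm:high}. If $p_n$ is the $n$-th orthonormal polynomial, Proposition~\ref{prop:compare} gives $\|p_n(L)V\|_1\leq C^n$. By Jensen's inequality and \eqref{eq:norms},
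\[
b_{n+1}\leq\|xp_n\|_{L^2(\nu_u)}\leq\|x^np_n\|_{L^2(\nu_u)}^{1/n}\leq\|L^np_n(L)V\|_1^{1/n}\leq Cn.\qedhere
\]
\end{proof}

\subsection{Proofs for non-integrable chains}

A chain has no room for branches. Their role is played by defects, which can be created at any time after the right end of the support has passed.

Write $B_x=B_{x-1,x}$. Let $\cG_m\subset\fm^{\otimes m}$ be the span of the entries of $M^m$ in case (B1), the line $\cc(\sigma^3)^{\otimes m}$ in case (B2), and the line $\cc(\sigma^1)^{\otimes m}$ in case (B3). For a matrix $A$ at the site $0$, a direct computation gives
\begin{equation}\label{eq:bulk}
B_{m+1}\cdots B_1A\in\fm\otimes\cG_m\otimes\fm .
\end{equation}
Let $P$ be the projection onto $\cG_m^\perp$ on the sites $1,\dots,m$. Let $L_{[1,m]}$ be the commutator with the sum of the terms that meet these sites. The \emph{defect map} is
\[
K=P\,L_{[1,m]}\,B_{m+2}\cdots B_1:\ \fa\to\fm^{\otimes(m+2)}\otimes\fa .
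\]

\begin{lemma}\label{lem:defect}
Under the hypotheses of Theorem~\ref{thm:chain}, $K$ is injective for some $m$.
\end{lemma}

\begin{proof}
Case (B1) is treated in Appendix~\ref{app:test}. In the other cases take $m=2$, and let $\sigma=\sigma^3$ for (B2) and $\sigma=\sigma^1$ for (B3). For non-zero $A\in\fa$, the operator $B_4\cdots B_1A$ is non-zero and has the factor $\sigma$ at the sites $1,2,3$. It commutes with $h_{12}$ and $h_{23}$. The commutators with $h_{01}$ and $f_1$ keep the factor $\sigma$ at the site $2$. The commutator with $f_2$ replaces it by $[f,\sigma]$, which is non-zero and orthogonal to $\sigma$. So $KA\neq0$.
\end{proof}

Fix such an $m$. We regard $L$ as a self-adjoint operator on the completion of $\cO$ for $\|\cdot\|_2$.

\begin{lemma}\label{lem:comb}
There is $\ell_0$ with the following property. For large $k$, put $\ell=k(m+2)+\ell_0$ and $s=\iota\ell$. Then there is an orthogonal projection $\Pi$ such that
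\begin{align}
\|\Pi\e^{\ii tL}V\|_2&\leq(C|t|)^s/s!\qquad(t\in\rr),\label{eq:real}\\
\|\Pi L^{s+k}V\|_2&\geq c^k\,k! .\label{eq:comb}
\end{align}
\end{lemma}

\begin{proof}
Divide the sites $1,\dots,k(m+2)$ into $k$ consecutive \emph{periods} of length $m+2$. The first $m$ sites of a period form its \emph{block}. Let $\Pi$ be the product of the copies of $P$ on the $k$ blocks and of the projection onto $\fa$ at the site $\ell$.

If $\iota=1$, let $g_x=h_{x-1,x}$, and let $\cH_x$ be the closed span of the operators supported in $(-\infty,x]$. If $\iota=2$, let $g_{2x-1}=h_{x-1,x}$ and $g_{2x}=f_x$. In this case let $\cH_{2x}$ be the closed span of the operators supported in $(-\infty,x]$, and $\cH_{2x-1}$ that of those which also commute with $\sigma^3_x$. In both cases:
\begin{itemize}
\item $V\in\cH_0$, and $\Pi$ vanishes on $\cH_{s-1}$;
\item the commutator with any term other than $g_{j+1}$ preserves $\cH_j$;
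\item $\ad g_{j+1}$ vanishes on $\cH_{j-1}$ for $j\geq1$.
\end{itemize}
Let $y_j(t)$ be the distance from $\e^{\ii tL}V$ to $\cH_j$, and set $y_{-1}=1$. The dynamics without the term $g_{j+1}$ is unitary and preserves $\cH_j$. Duhamel's formula gives $y_j(t)\leq C|\int_0^ty_{j-1}|$, and \eqref{eq:real} follows by iteration.

Now consider a word of length $s+k$ whose value is not annihilated by $\Pi$. By the properties above, it contains $g_1,\dots,g_s$, and their first occurrences come in this order. We call these occurrences the \emph{backbone}, and the other $k$ letters \emph{extra}. Each period has $\iota(m+2)$ backbone letters, namely those of the maps $B_x$ with $x$ in the period.

Suppose that no extra letter meets some block. Letters to the left of this block commute with the backbone letters that meet it, except for the first one. Letters to its right come after the last one, or else the value vanishes. By \eqref{eq:bulk}, the value then lies in $\cG_m$ on this block, and $\Pi$ annihilates it. So each block is met by an extra letter. No term meets two blocks, hence there is exactly one extra letter for each block.

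The extra letter of block $i$ comes after the first backbone letter of period $i$. It commutes with all letters belonging to later periods and with the final $\iota\ell_0$ backbone letters, because it does not touch the last site of period $i$. We build the words by inserting the extra letters into the backbone in the order $i=k,k-1,\dots,1$. There are two kinds of insertion for block $i$.
\begin{itemize}
\item The letter is placed after the last backbone letter of period $i$. There are $N_i$ such positions, where $N_i\geq k-i+\ell_0+1$ does not depend on the earlier insertions. All of them give the same value. Summing over the letter and applying $P$ gives $N_iK$.
\item The letter is placed between two backbone letters of period $i$, and after its own first occurrence if it is one of the $g_j$. Summing over these choices and applying $P$ gives a map $K':\fa\to\fm^{\otimes(m+2)}\otimes\fa$ that does not depend on $i$, $k$ or $\ell_0$.
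\end{itemize}
Consequently
\[
\Pi L^{s+k}V=B_\ell\cdots B_{\ell-\ell_0+1}\,(N_kK+K')\cdots(N_1K+K')\,V,
\]
where the factor with $N_i$ is translated to period $i$. The first factor annihilates the component of $V$ in $\fa^\perp$ at the site $0$. Since $K$ is injective, we can fix $\ell_0\geq1$ so that $N_iK+K'$ is bounded below by $cN_i$ on $\fa$. As $\prod_iN_i\geq k!$, \eqref{eq:comb} follows from \eqref{eq:seed}.
\end{proof}

The bound \eqref{eq:comb} alone is far from maximal growth, since $k$ is only a fraction of $s+k$. But no function of small exponential type can satisfy both \eqref{eq:real} and \eqref{eq:comb}.

\begin{proof}[Proof of Theorem~\ref{thm:chain}]
Let $k$, $s$ and $\Pi$ be as in Lemma~\ref{lem:comb}, and let $n=s+k$. Note that $n\leq Ck$. For a constant $R\geq1$ to be chosen, put $E=s/R$. Decompose $V=V_<+V_>$ according to whether $|L|\leq E$ or $|L|>E$. We claim that
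\begin{equation}\label{eq:tail1}
\|V_>\|_2\geq\e^{-Cs\log s}.
\end{equation}

We may assume that $\|V_>\|_2\leq1/s!$. The entire function $F(z)=\Pi\e^{\ii zL}V_<$ has norm at most $\e^{E|\operatorname{Im}z|}$. By \eqref{eq:real}, $\|F(t)\|_2\leq C^s|t\pm\ii|^s/s!$ for real $t$. The function $\e^{\pm\ii Ez}(z\pm\ii)^{-s}F(z)$ is bounded in the half-plane $\pm\operatorname{Im}z\geq0$, so by the Phragm\'en--Lindel\"of principle
\[
\|F(z)\|_2\leq C^s(|z|+1)^s\,\e^{E|z|}/s!\qquad(z\in\cc).
\]
Cauchy's estimate on the circle $|z|=R$, together with $n!/s!\leq2^nk!$, gives
\[
\|\Pi L^nV_<\|_2\leq\frac{n!}{R^n}\,\frac{(2\e CR)^s}{s!}\leq\Big(\frac{C}{R}\Big)^kk!
\]
with $C$ independent of $R$. Fix $R$ so that this is at most half of the right-hand side of \eqref{eq:comb}. Then $\|L^nV_>\|_2\geq c^kk!/2\geq1$ for large $k$. Hence
\[
1\leq\|L^nV_>\|_2^2\leq\|V_>\|_2\,\|L^{2n}V\|_2\leq(Cn)^{2n}\,\|V_>\|_2 ,
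\]
which proves \eqref{eq:tail1}.

For every $N$ we now have $\|L^NV\|_2\geq(s/R)^N\e^{-Cs\log s}$. The available values of $s$ form an arithmetic progression. For large $N$ we can choose $s\in[a_N,2a_N]$, and we obtain $\|L^NV\|_2\geq(ca_N)^N$.
\end{proof}

\appendix

\section{The three-site test and the defect map}\label{app:test}

We prove Lemma~\ref{lem:defect} in case (B1). Assume that $h$ is injective.

For $k\geq1$ let $\cA_k=\fg\otimes\fm^{\otimes(k-1)}\otimes\fg$, viewed as operators on the sites $0,\dots,k$. For $X\in\cA_k$ and $Y\in\cA_l$, let $X\circ Y\in\cA_{k+l}$ be the commutator of $X$ with the translate of $Y$ to the sites $k,\dots,k+l$. This product is associative by the Jacobi identity. Left and right multiplication by $h$ are injective, by irreducibility. The $n$-th power of $h$ is
\[
h^{(n)}=\sum_{a,b}S_a\otimes(M^{n-1})_{ab}\otimes T_b=:SM^{n-1}T ,
\]
and factors $h^{(0)}$ are to be omitted below. Write $h_j=h_{j-1,j}$. Let $D_1$ and $D_2$ be the components in $\cA_2$ of $(\ad h_2)^2h_1$ and $(\ad h_1)^2h_2$. Put
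\[
h'=[f\otimes\one+\one\otimes f,h],\qquad\cD=\tfrac12(D_2-D_1)+h'\circ h .
\]
In the commutator of Definition~\ref{def:test}, the components in $\cA_3$ cancel. The component in $\cA_2$ is
\[
D_2-D_1+h'\circ h+h\circ h'+h\circ Y-Y\circ h=2\cD-(Y+h')\circ h+h\circ(Y+h').
\]
So the chain passes the test if and only if
\begin{equation}\label{eq:test}
\cD=Y\circ h-h\circ Y\quad\text{for some }Y\in\cA_1 .
\end{equation}
We assume that $K$ is injective for no $m$, and we deduce \eqref{eq:test} in five steps.

\paragraph{Step 1: a commutator formula.}
Let $H_n$ be the sum of the terms supported in $[0,n]$. For $1<j<n$, let $\alpha$ be $h^{(j-1)}$ on the sites $0,\dots,j-1$, and let $\beta$ be $h^{(n-j)}$ on the sites $j,\dots,n$. Denote $\ad h_j$ by a dot. Then $h^{(n)}=[\alpha,\dot\beta]=-[\dot\alpha,\beta]$. Applying $\ad h_j$ to both expressions and averaging, we get
\[
2[h_j,h^{(n)}]=[\alpha,\ddot\beta]-[\ddot\alpha,\beta]=h^{(j-1)}\circ D_2\circ h^{(n-j-1)}-h^{(j-2)}\circ D_1\circ h^{(n-j)} .
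\]
The fields act as a derivation that sends $h$ to $h'$. Hence
\begin{equation}\label{eq:Sigma}
[H_n,h^{(n)}]=\Sigma_n+R_n,\qquad\Sigma_n=\sum_{i=0}^{n-2}h^{(i)}\circ\cD\circ h^{(n-2-i)},
\end{equation}
where
\[
R_n=[h_1+h_n,h^{(n)}]-\tfrac12D_2\circ h^{(n-2)}+\tfrac12h^{(n-2)}\circ D_1+h^{(n-1)}\circ h' .
\]
Each term of $R_n$ differs from the product $SM^{n-1}T$ only on the first three or the last three sites.

\paragraph{Step 2: absence of defects.}
Let $v$ be a linear functional on $\fm^{\otimes p}$ that vanishes on $\cG_p$. Take the commutator of each entry of $M^{p+2}$ with the sum of the terms that meet the $p$ middle sites, and then apply $v$ on these sites. Call the resulting matrix $\Theta_v$.

Take $m=p+2m_0+1$, and apply $v$ to $KA$ on the sites $m_0+2,\dots,m_0+p+1$. This operation annihilates $\cG_m$, so the projection $P$ can be dropped. Terms that do not meet these $p$ sites give zero. The result is
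\[
\pm\sum_{a,b}[A,S_a]\otimes(M^{m_0}\Theta_vM^{m_0})_{ab}\otimes T_b .
\]
If $\Theta_v\neq0$, this is non-zero for every non-zero $A\in\fg$, because $h$ is injective. Our assumption therefore forces $\Theta_v=0$ for all $p$ and $v$. Using such $v$ on the sites $3,\dots,n-3$ in \eqref{eq:Sigma}, we obtain
\begin{equation}\label{eq:inG}
\Sigma_n\in\fm^{\otimes3}\otimes\cG_{n-5}\otimes\fm^{\otimes3}.
\end{equation}

\paragraph{Step 3: reduction to boundary terms.}
Fix a large $n$, and split the sites $3,\dots,n-3$ into three segments of length at least $\max(m_0,3)$. By injectivity there are functionals $u_a$, $z$ and $u'_b$ on these segments that send the corresponding powers of $M$ to the matrix units $E_{a1}$, $E_{11}$ and $E_{1b}$. The functionals $u_a\otimes z\otimes u'_b$ are dual to the entries $(M^{n-5})_{ab}$.

In each summand of $\Sigma_n$, the three sites of $\cD$ lie either to the left of the third segment or to the right of the first. In the first case, $u_a\otimes z\otimes u_b'$ sends the summand to an operator $X_a\otimes(M^2T)_b$ with $X_a$ independent of $b$. In the second case it gives $(SM^2)_a\otimes X'_b$ with $X'_b$ independent of $a$. Adding the summands and expanding \eqref{eq:inG} in the entries of $M^{n-5}$, we find $X,X'\in\cA_3$ with
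\[
\Sigma_n=X\circ h^{(n-3)}+h^{(n-3)}\circ X' .
\]

\paragraph{Step 4: cancellation of the factors $h$.}
By definition, $\Sigma_n\circ h-h\circ\Sigma_n=\cD\circ h^{(n-1)}-h^{(n-1)}\circ\cD$. With Step 3 this gives $U\circ h^{(n-3)}=h^{(n-3)}\circ U'$, where $U'\in\cA_4$ and
\[
U=\cD\circ h^{(2)}-X\circ h+h\circ X .
\]
Write $U\circ h=\sum_aU_a\otimes T_a$ and $h\circ U'=\sum_bS_b\otimes U'_b$. Comparing the coefficients of the entries of $M^{n-8}$ on the sites $5,\dots,n-4$, we get
\[
U_a\otimes(M^4T)_b=(SM^4)_a\otimes U'_b\qquad\text{for all }a,b .
\]
Some $(M^4T)_b$ is non-zero, so $U_a=\lambda(SM^4)_a$ for a scalar $\lambda$. Thus $U=\lambda h^{(4)}$, that is,
\begin{equation}\label{eq:cancel}
(\cD-\lambda h^{(2)})\circ h^{(2)}=X\circ h-h\circ X .
\end{equation}

Now let $Z\in\cA_k$ with $k\geq2$, and suppose that $h\circ Z\in\cA_k\circ h$. Then $Z\in\cA_{k-1}\circ h$. Indeed, being a right multiple of $h$ is a linear condition on the last two sites, while left multiplication by $h$ acts injectively on the first site only.

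By \eqref{eq:cancel} this applies to $X$, so $X=W\circ h$. Cancelling $h$ on the right gives $(\cD-\lambda h^{(2)})\circ h=W\circ h-h\circ W$. In the same way $W=Y\circ h$ with $Y\in\cA_1$, and
\[
\cD=\lambda h^{(2)}+Y\circ h-h\circ Y .
\]

\paragraph{Step 5: $\lambda=0$.}
Formula \eqref{eq:Sigma} now reads
\[
[H_n,h^{(n)}]=(n-1)\lambda h^{(n)}+Y\circ h^{(n-1)}-h^{(n-1)}\circ Y+R_n
\]
for all large $n$. The entries of $SM^{m_0+2}$ are linearly independent, and so are those of $M^{m_0+2}T$. Hence each term after the first on the right is the image of $h^{(n)}$ under a fixed linear map on its first or last $m_0+3$ sites. Its norm is thus at most $C\|h^{(n)}\|_2$.

The operator $h^{(n)}$ is non-zero, and it is self-adjoint or skew-adjoint. By cyclicity of the trace, it is orthogonal to $[H_n,h^{(n)}]$. Therefore $(n-1)|\lambda|\leq C$ for all large $n$. So $\lambda=0$ and \eqref{eq:test} holds.\qed

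\section{Verification of the hypotheses}\label{app:check}

\begin{proof}[Proof of Proposition~\ref{prop:generic}]
Let $(S_a)$ be a self-adjoint orthonormal basis of $\fg$, and let $h_*=\sum_aS_a\otimes S_a$. Condition (A1) holds when $h^1$ and $h^2$ have full rank $q^2-1$, as $h_*$ does. Condition (A3) says that two linear maps, which depend linearly on $\Phi(\cube)$, are injective. It holds when $\Phi(\cube)$ is $h_*$ on the sites $0$ and $re_2$, tensored with $S_1$ on each other site.

We turn to (B1). For $h_*$, linear functionals send $M$ to the matrices of the maps $\ad Z$, $Z\in\fg$. The span of the products of $m$ such maps increases with $m$, because $\fg=[\fg,\fg]$. By Burnside's theorem it is all of $\operatorname{End}\fg$ for large $m$. So $h_*$ is injective, and $h$ is injective of full rank outside a proper algebraic subset.

The operators $h'\circ h$, $Y\circ h$ and $h\circ Y$ are traceless at the middle site. Thus \eqref{eq:test} fails if the partial trace of $D_2-D_1$ over the middle site is non-zero. This partial trace is a polynomial in $h$, and it remains to see that it does not vanish identically. Take $h=\sum_{a,b}J_{ab}\,s^a\otimes s^b$, where $s^1,s^2,s^3$ are the spin matrices on $\cc^q$ and $J$ is real. The partial trace of $D_2$ is
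\[
\sum_{a,b,c}\tr(T_c[T_a,S_b])\,[S_c,S_a]\otimes T_b,\qquad\text{where now } S_a=s^a,\quad T_a=\sum_bJ_{ab}s^b .
\]
Its matrix of coefficients is a fixed non-zero multiple of $(\operatorname{cof}J)J$, where $\operatorname{cof}J$ is the cofactor matrix. For $D_1$ we get the same multiple of $J\operatorname{cof}J$. These differ when $J$ is invertible and not normal.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:half}]
Suppose that all terms commute, and let $H'$ be the sum of those that meet $\Lambda$. Then $\Gamma_t=\e^{-\ii t(H'+V)}\e^{\ii tH'}$ and $\tau^s(\Gamma_t)=\e^{\ii sH'}\Gamma_t\e^{-\ii sH'}$. Hence $|\Delta Q|\leq2\|H'\|$ almost surely.

Let $d\geq2$. If at least two $J_a$ are non-zero, (A1) holds. If exactly one is non-zero and the field is not parallel to its axis, (A2) holds after a rotation. In the remaining cases all terms commute. This proves (i).

Let $d=1$, and exclude the listed cases. If one or two $J_a$ are non-zero, (B3) or (B2) holds after a rotation. It remains to verify (B1) when $J=\operatorname{diag}(J_1,J_2,J_3)$ is invertible and $h'\neq0$.

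Linear functionals send $M$ to the matrices $J\varepsilon$ with $\varepsilon$ antisymmetric. If $G$ is a diagonal square root of $J$, then $J\varepsilon J\varepsilon'=G(G\varepsilon G)(G\varepsilon'G)G^{-1}$. Products of two antisymmetric $3\times3$ matrices span all $3\times3$ matrices. So $h$ is injective with $m_0=2$.

The operators $\sigma^a\otimes\sigma^a$ commute, and therefore
\[
(\ad h)^2(\one\otimes\sigma^b)=4\Big(\sum_{a\neq b}J_a\,\sigma^a\otimes\sigma^a\Big)^2(\one\otimes\sigma^b).
\]
It follows that $D_2=-8J_1J_2J_3\sum_b\sigma^b\otimes\one\otimes\sigma^b$, and $D_1=D_2$ by reflection. Thus $\cD=h'\circ h$, and \eqref{eq:test} reads $Z\circ h=h\circ Y$ with $Z=Y-h'$.

Write $Z=\sum_aS_a\otimes z(T_a)$ and $Y=\sum_ay(S_a)\otimes T_a$, with linear maps $z$ and $y$ of $\fg$. Identify $\fg$ with $\cc^3$ and the commutator with a multiple of the cross product. The equation becomes $z(A)\times B=A\times y(B)$ for all $A$ and $B$. Taking the dot product with $A$ shows that $z(A)$ is always parallel to $A$, so $z$ is a scalar. Then $y$ is the same scalar, so $Z=Y$ and $h'=0$. This is excluded, and the chain fails the test.
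\end{proof}

\end{document}
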